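\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lefschetz property for complete intersections]{The strong Lefschetz property in degree one for complete intersections of forms of equal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the log canonical threshold of the dual form of an Artinian Gorenstein algebra from below by the degrees of its equations, and from above by the rank of its Hessian. Comparing the two bounds, we prove that in characteristic zero every Artinian complete intersection of forms of equal degree, in any number of variables, has the strong Lefschetz property in degree one.
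\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Lefschetz properties of complete intersections. Let $\kk$ be a field of characteristic zero, let $S=\kk[x_1,\ldots,x_n]$ with $n\geq 2$, and let $f_1,\ldots,f_n$ be a regular sequence of forms of degrees $d_1,\ldots,d_n\geq 2$. The quotient $R=S/(f_1,\ldots,f_n)=\bigoplus_{i=0}^rR^i$ is an \emph{Artinian complete intersection}, with socle degree $r=\sum_i(d_i-1)$. One says that $R$ has the \emph{strong Lefschetz property in degree $i$} if
\[
l^{r-2i}\colon R^i\rightarrow R^{r-i}
\]
is an isomorphism for a general linear form $l$. If this holds for all $i\leq r/2$, then $R$ has the \emph{strong Lefschetz property}.

Our main result is the following.

\begin{theorem}
\label{thm:main}
If $d_1=\cdots=d_n$, then $R$ has the strong Lefschetz property in degree one. More generally, this holds whenever
\begin{equation}
\label{eq:balanced}
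\sum_{i=1}^n(d-d_i)\leq d-2,\qquad\text{where } d=\max_i d_i .
\end{equation}
\end{theorem}

No genericity assumption is made on the forms $f_i$. In particular, the theorem applies to every complete intersection of quadrics, and to the Jacobian ring of every smooth hypersurface of degree at least three.

It has long been conjectured that every Artinian complete intersection in characteristic zero has the strong Lefschetz property; see \cite{RRR,HMNW}, and \cite{DGI} for Jacobian rings. The conjecture is known for $n=2$ \cite{HMNW}, and for special families such as monomial complete intersections \cite{St,Wat} and coinvariant rings of finite real reflection groups \cite{McD}. The latter also satisfy the Hodge--Riemann relations \cite{EW}. These families have additional structure: for instance, McDaniel's proof in \cite{McD} presents the coinvariant ring as an iterated free extension. An arbitrary complete intersection has no such presentation.

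For arbitrary equations the conjecture is immediate in degree zero, but it has remained open already in degree one. There it asserts that a certain form has non-zero Hessian. For equal degrees this form is the \emph{associated form} of Alper and Isaev \cite{AI}; see Wang \cite{Wa} for a recent account of the problem. For $n\leq4$ the assertion follows from the theorem of Gordan and Noether \cite{GN}, which fails for general forms in five or more variables. Bricalli, Favale and Pirola \cite{BFP} proved it for five quadrics in five variables. Other results valid for all $n$ treat multiplication by $l$ itself and not by the critical power $l^{r-2}$. For example, Boij, Migliore, Mir\'o-Roig and Nagel \cite{BMMN} show that for equations of degree $d$ it is injective up to degree $(3d-1)/2$. Theorem \ref{thm:main} settles degree one for equations of equal degree in every codimension. It does not settle the conjecture in degrees $i\geq 2$, nor for arbitrary unequal degrees.

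The idea of the proof comes from birational geometry. From now on let $\kk=\C$; the general case is deduced in Section 5. Let $R=S/I$ be any graded Artinian Gorenstein algebra of socle degree $r$, put $V=S^1$, and fix an isomorphism $\int\colon R^r\rightarrow\C$. The \emph{dual form} of $R$ is the polynomial
\[
F(l)=\int l^r,\qquad l\in V .
\]
If the Hessian of $F$ vanishes, then $V$ is covered by affine lines on which $F$ is constant. This forces $F$ to be very singular at the points at infinity of these lines. On the other hand, equations of low degree in $I$ prevent $F$ from being very singular. The invariant that makes both statements precise is the log canonical threshold $\lct(F)$, whose definition is recalled in Section 2.

\begin{theorem}
\label{thm:lower}
Let $R=S/I$ be a graded Artinian Gorenstein algebra of socle degree $r\geq1$ with dual form $F$. If $I$ contains a regular sequence of $n$ forms of degrees at most $d$, then
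\[
\lct(F)\geq\frac{1}{d-1}.
\]
\end{theorem}

\begin{theorem}
\label{thm:upper}
Let $F$ be a non-zero form of degree $r\geq2$ whose Hessian matrix has rank $\rho$ at a general point. Then
\[
\lct(F)\leq\frac{\rho}{r}.
\]
\end{theorem}

Together these give $\rho\geq r/(d-1)$, and for a complete intersection of forms of degree $d$ the right side is exactly $n$. Both theorems are proved through explicit estimates along arcs, and the deduction of Theorem \ref{thm:main} from those estimates uses no resolution of singularities.

Theorem \ref{thm:lower} has two close predecessors. In \cite{BFP} the dimension of the set of linear forms with $l^j=0$ is bounded, for quadrics, by differentiating this equation and estimating the linear annihilator of $l^{j-1}$. We borrow this idea, and apply it to the orders of vanishing of all the powers $l^j$ at once. Fedorchuk \cite{Fe} proved that associated forms are semistable in the sense of geometric invariant theory. This is our estimate for arcs that are diagonal in linear coordinates (see Corollary \ref{cor:associated}). The arcs that arise from a vanishing Hessian are in general not of this kind, which is why the stronger statement is needed. The geometric input to Theorem \ref{thm:upper} is a classical identity of Gordan and Noether \cite{GN}.

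The paper is arranged as follows. Section 2 introduces the arcs we use and proves Theorem \ref{thm:lower}. Section 3 constructs an arc from the kernel of the Hessian and proves Theorem \ref{thm:upper}. Section 4 combines the two estimates into a Lefschetz theorem for Gorenstein algebras. Section 5 proves Theorem \ref{thm:main} and draws consequences for complete intersections. Section 6 contains some concluding remarks.

\section{Gorenstein Algebras and the Proof of Theorem \ref{thm:lower}}

Unadorned tensor products are over $\C$. We write $a_1,\ldots,a_n$ for the coordinates on $V$, so that a linear form is $l=\sum_ia_ix_i$. Recall that $R$ is Gorenstein of socle degree $r$ when the pairings
\[
R^j\times R^{r-j}\rightarrow\C,\qquad (z,y)\mapsto\int zy
\]
are perfect. Up to a scalar, $F$ is the Macaulay dual generator of $R$. It is non-zero, because the $r$-th powers of linear forms span $S^r$.

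In this section $R=S/I$ and $d$ are as in Theorem \ref{thm:lower}. The hypothesis implies that $d\geq2$, and that the forms of degree $d$ in $I$ have no common zero except the origin. It is used only through the following standard fact.

\begin{lemma}
\label{lem:ann}
Let $\kappa$ be a field containing $\C$, and let $z\in R^j\otimes\kappa$ be non-zero. If $z$ is annihilated by a subspace $W\subseteq V\otimes\kappa$ of codimension $q$, then
\[
r-j\leq q(d-1).
\]
\end{lemma}

\begin{proof}
The ring $(S\otimes\kappa)/(W)$ is a polynomial ring in $q$ variables. The images in it of the forms of degree $d$ in $I$ have no common zero except the origin, over the algebraic closure of $\kappa$. Since $\kappa$ is infinite, $q$ general linear combinations of these images form a regular sequence. Hence $(R\otimes\kappa)/(W)$ vanishes in all degrees greater than $q(d-1)$.

By duality there is $y\in R^{r-j}\otimes\kappa$ with $zy\neq0$. As $zW=0$, the element $y$ is not in the ideal $(W)$. So $(R\otimes\kappa)/(W)$ is non-zero in degree $r-j$.
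\end{proof}

We will measure the singularities of $F$ along families of arcs in $V$. The parameters of the family are placed in the ring of coefficients, and are varied by means of derivations.

\begin{definition}
\label{def:arc}
A \emph{framed arc} in $V$ consists of
\begin{enumerate}
\item a discrete valuation ring $\cO$ containing $\C$, with uniformizer $\tau$ and valuation $\ord$;
\item $\C$-derivations $\partial_1,\ldots,\partial_n$ of $\cO$ with $\partial_i\tau\in\tau\cO$;
\item an element $\gamma\in V\otimes\cO$ whose Jacobian
\[
J(\gamma)=\det(\partial_1\gamma,\ldots,\partial_n\gamma)\in\cO
\]
is non-zero.
\end{enumerate}
The determinant is taken in the basis $x_1,\ldots,x_n$.
\end{definition}

\begin{lemma}
\label{lem:basic}
For a framed arc the following hold.
\begin{enumerate}
\item Each $\partial_i$ preserves every ideal of $\cO$.
\item The coordinates $\gamma_1,\ldots,\gamma_n$ of $\gamma$ are algebraically independent over $\C$. In particular $F(\gamma)\neq0$.
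\end{enumerate}
\end{lemma}

\begin{proof}
The non-zero ideals of $\cO$ are the ideals $\tau^m\cO$, so (1) follows from the Leibniz rule. For (2), suppose that $P$ is a non-zero polynomial of least degree with $P(\gamma)=0$. Applying $\partial_i$ gives $\sum_j(\partial P/\partial a_j)(\gamma)\,\partial_i\gamma_j=0$ for all $i$. Since $J(\gamma)\neq0$, all partial derivatives of $P$ vanish at $\gamma$. By minimality they are all zero, so $P$ is a non-zero constant. This is absurd.
\end{proof}

The next proposition is the central estimate of the paper.

\begin{proposition}
\label{prop:key}
Every framed arc satisfies
\begin{equation}
\label{eq:key}
\ord F(\gamma)\leq(d-1)\ord J(\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Write $R_\cO=R\otimes\cO$ and $\kappa=\cO/\tau\cO$, and use a bar for reduction modulo $\tau$. Since $F(\gamma)\neq0$, the powers $\gamma^0,\ldots,\gamma^r$ are non-zero in the free $\cO$-module $R_\cO$. Write
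\[
\gamma^j=\tau^{o_j}z_j,\qquad z_j\in R^j\otimes\cO,\qquad\bar z_j\neq0,
\]
and put $\delta_j=o_{j+1}-o_j\geq0$ for $0\leq j<r$. We have $o_0=0$ and $o_r=\ord F(\gamma)$, so
\begin{equation}
\label{eq:telescope}
\ord F(\gamma)=\delta_0+\cdots+\delta_{r-1}.
\end{equation}

Let $\Lambda\subseteq V\otimes\cO$ be the $\cO$-span of $\partial_1\gamma,\ldots,\partial_n\gamma$. By the theory of elementary divisors, there are a basis $e_1,\ldots,e_n$ of $V\otimes\cO$ and integers $b_1\geq\cdots\geq b_n\geq0$ such that $\tau^{b_1}e_1,\ldots,\tau^{b_n}e_n$ is a basis of $\Lambda$. Then
\begin{equation}
\label{eq:colength}
\ord J(\gamma)=b_1+\cdots+b_n .
\end{equation}
We will bound each $\delta_j$ by one of the $b_i$.

Let $\partial_i$ act on $R_\cO$ through the second factor. It is a derivation of this commutative ring, and it preserves each submodule $\tau^mR_\cO$ by Lemma \ref{lem:basic}. Therefore
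\[
(j+1)\,\gamma^j\,\partial_i\gamma=\partial_i\big(\gamma^{j+1}\big)\in\tau^{o_{j+1}}R_\cO .
\]
Dividing by $(j+1)\tau^{o_j}$, we obtain $\Lambda z_j\subseteq\tau^{\delta_j}R_\cO$. In particular $\tau^{b_i}e_iz_j\in\tau^{\delta_j}R_\cO$, and hence
\[
\bar e_i\,\bar z_j=0\qquad\text{whenever }b_i<\delta_j .
\]
Let $q$ be the number of indices $i$ with $b_i\geq\delta_j$. The vectors $\bar e_i$ form a basis of $V\otimes\kappa$, so $\bar z_j$ is annihilated by a subspace of codimension $q$. Lemma \ref{lem:ann} gives $q\geq p(j)$, where
\[
p(j)=\left\lceil\frac{r-j}{d-1}\right\rceil\geq1 .
\]
Thus $p(j)\leq n$, and since the $b_i$ are non-increasing,
\[
\delta_j\leq b_{p(j)} .
\]
As $j$ runs from $0$ to $r-1$, the function $p(j)$ takes each value at most $d-1$ times. Summing over $j$, and using \eqref{eq:telescope} and \eqref{eq:colength}, we get \eqref{eq:key}.
\end{proof}

We now pass to log canonical thresholds; see \cite[Section 8]{Ko} for background. Let $\pi\colon X\rightarrow V$ be a proper birational morphism from a smooth variety, and let $E\subset X$ be a prime divisor. Write $N(E)$ for the order of $F\circ\pi$ along $E$, and $A(E)-1$ for the order of the Jacobian determinant of $\pi$ along $E$. By definition,
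\[
\lct(F)=\inf\frac{A(E)}{N(E)},
\]
the infimum being over all $X$ and $E$ with $N(E)>0$. The following lemma is a version of the well-known description of this number by arcs \cite{ELM}. We include the short proof.

\begin{lemma}
\label{lem:lct}
For any non-constant polynomial $F$ on $V$,
\[
\lct(F)=\inf\frac{\ord J(\gamma)}{\ord F(\gamma)},
\]
where $\gamma$ runs over the framed arcs with $\ord F(\gamma)>0$.
\end{lemma}

\begin{proof}
Given $X$ and $E$, choose \'etale coordinates $y_1,\ldots,y_n$ near a general point of $E$, with $E$ defined by $y_1=0$. Let $\cO$ be the local ring of $X$ along $E$, and let $\gamma\in V\otimes\cO$ be the point given by $\pi$. Put
\[
\partial_1=y_1\frac{\partial}{\partial y_1},\qquad\partial_i=\frac{\partial}{\partial y_i}\quad(i\geq2).
\]
This is a framed arc with $\ord F(\gamma)=N(E)$ and $\ord J(\gamma)=A(E)$. So the infimum over arcs is at most $\lct(F)$.

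Conversely, let $\gamma$ be a framed arc, and let $\pi\colon X\rightarrow V$ be a log resolution of $F$. By Lemma \ref{lem:basic}(2), the morphism $\gamma\colon\operatorname{Spec}\cO\rightarrow V$ is dominant. As $\pi$ is proper and birational, $\gamma$ lifts to $X$. On a neighbourhood of the image of the closed point there are \'etale coordinates $y_1,\ldots,y_n$ such that, up to units,
\[
F\circ\pi=\prod_jy_j^{N_j},\qquad\det\Big(\frac{\partial(a_i\circ\pi)}{\partial y_j}\Big)=\prod_jy_j^{A_j-1}.
\]
Here $A_j\geq\lct(F)N_j$ for every $j$, by the definition of the threshold. Let $\eta_j\in\cO$ be the pull-back of $y_j$, which is non-zero by dominance. By the chain rule, $J(\gamma)$ is a unit times $\det(\partial_i\eta_j)\prod_j\eta_j^{A_j-1}$. By Lemma \ref{lem:basic}(1) we have $\partial_i\eta_j\in\eta_j\cO$, so $\det(\partial_i\eta_j)$ is divisible by $\prod_j\eta_j$. Hence
\[
\ord J(\gamma)\geq\sum_jA_j\ord\eta_j\geq\lct(F)\sum_jN_j\ord\eta_j=\lct(F)\ord F(\gamma).\qedhere
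\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Proposition \ref{prop:key}, every ratio in Lemma \ref{lem:lct} is at least $1/(d-1)$.
\end{proof}

\section{Hessians and the Proof of Theorem \ref{thm:upper}}

In this section $F$ is any non-zero form of degree $r\geq2$ on $V$. Its differential is the \emph{polar map} $\nabla F\colon V\rightarrow V^*$. The derivative of the polar map at $l$ is the Hessian $H(l)\colon V\rightarrow V^*$, which is a symmetric linear map. Let $\rho$ be the maximal rank of $H(l)$, and let $\Omega\subseteq V$ be the dense Zariski open set on which this rank is attained.

\subsection{The fibers of the polar map}

The following identity goes back to Gordan and Noether \cite{GN}.

\begin{lemma}
\label{lem:GN}
If $l\in\Omega$ and $m\in\ker H(l)$, then $F(l+m)=F(l)$.
\end{lemma}

\begin{proof}
The polar map has constant rank $\rho$ on $\Omega$. So it maps a small analytic neighbourhood of $l$ submersively onto a $\rho$-dimensional submanifold $Z\subseteq V^*$. Let $z=\nabla F(l)$, and let $\Phi$ be the connected component containing $l$ of the fiber over $z$ in this neighbourhood. For $l'\in\Phi$, the image of $H(l')$ is $T_zZ$. As $H(l')$ is symmetric,
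\[
T_{l'}\Phi=\ker H(l')=(T_zZ)^\perp=\ker H(l).
\]
The tangent space of $\Phi$ is thus constant, and $\Phi$ is an open subset of the affine space $l+\ker H(l)$. Since $\nabla F$ is a polynomial map, it equals $z$ on the whole of this affine space. Consequently
\[
F(l+m)-F(l)=\langle z,m\rangle .
\]
Euler's formula gives $(r-1)z=H(l)l$. By symmetry, $(r-1)\langle z,m\rangle=\langle H(l)m,l\rangle=0$.
\end{proof}

\subsection{An arc at infinity}

We follow the lines of Lemma \ref{lem:GN} to infinity, and regard them there as a family of arcs.

\begin{proposition}
\label{prop:arc}
There is a framed arc $\gamma$ with
\[
\ord F(\gamma)=r\qquad\text{and}\qquad\ord J(\gamma)\leq\rho .
\]
\end{proposition}

\begin{proof}
Treat $a=(a_1,\ldots,a_n)$ as indeterminates, and let $l=\sum_ia_ix_i$. Put $c=n-\rho$, and choose a basis $m_1,\ldots,m_c$ of the kernel of $H(l)$ in $V\otimes\C(a)$. After renumbering the variables, we may assume that
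\[
x_1,\ldots,x_\rho,m_1,\ldots,m_c
\]
is a basis of $V\otimes\C(a)$. Let $u=(u_1,\ldots,u_c)$ be further indeterminates, and put $m=\sum_ju_jm_j$. By Lemma \ref{lem:GN}, the identity
\begin{equation}
\label{eq:flow}
F\Big(l+\sum_ju_jm_j\Big)=F(l)
\end{equation}
holds for general complex values of $a$ and all values of $u$. It therefore holds in $\C(a)[u]$.

Let $K=\C(a,u)$, let $\cO=K[\tau]_{(\tau)}$, and define
\[
\gamma=m+\tau l\in V\otimes\cO .
\]
Substituting $u_j/\tau$ for $u_j$ in \eqref{eq:flow}, we find
\[
F(\gamma)=\tau^rF(l+m/\tau)=\tau^rF(l).
\]
Since $F(l)$ is a non-zero element of $K$, this has order $r$.

For the frame take the $n$ derivations
\[
\frac{\partial}{\partial a_1},\ldots,\frac{\partial}{\partial a_\rho},\ \frac{\partial}{\partial u_1},\ldots,\frac{\partial}{\partial u_c},
\]
all of which annihilate $\tau$. We have
\[
\frac{\partial\gamma}{\partial a_i}=\tau x_i+\frac{\partial m}{\partial a_i},\qquad\frac{\partial\gamma}{\partial u_j}=m_j,
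\]
and the vectors $\partial m/\partial a_i$ and $m_j$ lie in $V\otimes K$. Hence $J(\gamma)$ is a polynomial in $\tau$ over $K$ of degree at most $\rho$. Its coefficient of $\tau^\rho$ is
\[
\det(x_1,\ldots,x_\rho,m_1,\ldots,m_c)\neq0 .
\]
Thus $J(\gamma)\neq0$ and $\ord J(\gamma)\leq\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Apply Lemma \ref{lem:lct} to the arc of Proposition \ref{prop:arc}.
\end{proof}

\section{Lefschetz Properties}

We return to a graded Artinian Gorenstein algebra $R=S/I$ over $\C$, of socle degree $r\geq2$ and with dual form $F$. The first lemma is the degree one case of the Hessian criterion of \cite{MW}.

\begin{lemma}
\label{lem:hess}
For every $l\in V$, the Hessian $H(l)$ has the same kernel as the map $V\rightarrow R^{r-1}$ given by $v\mapsto l^{r-2}v$.
\end{lemma}

\begin{proof}
Differentiating $F(l)=\int l^r$ twice gives
\[
\langle H(l)v,v'\rangle=r(r-1)\int l^{r-2}vv' .
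\]
The map $V\rightarrow R^1$ is surjective, and the pairing of $R^{r-1}$ with $R^1$ is perfect. So the right side vanishes for all $v'$ if and only if $l^{r-2}v=0$.
\end{proof}

\begin{proposition}
\label{prop:rank}
Suppose that $I$ contains a regular sequence of $n$ forms of degrees at most $d$. Then for a general linear form $l$, the map
\[
l^{r-2}\colon R^1\rightarrow R^{r-1}
\]
has rank at least $r/(d-1)$. In particular, it is an isomorphism if $r>(n-1)(d-1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hess}, the rank in question is the generic rank $\rho$ of the Hessian. Let $\gamma$ be the arc of Proposition \ref{prop:arc}. By Proposition \ref{prop:key},
\[
r=\ord F(\gamma)\leq(d-1)\ord J(\gamma)\leq(d-1)\rho .
\]
If $r>(n-1)(d-1)$, then $\rho>n-1$. Since $\dim R^{r-1}=\dim R^1\leq n$, the map is then an isomorphism.
\end{proof}

\begin{remark*}
The bounds are sharp for all $d\geq2$ and $1\leq q\leq n$ with $q(d-1)\geq2$. For
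\[
I=(x_1^d,\ldots,x_q^d,x_{q+1},\ldots,x_n),
\]
the dual form is a multiple of $(a_1\cdots a_q)^{d-1}$. Here $r=q(d-1)$, $\rho=q$ and $\lct(F)=1/(d-1)$. So equality holds in Theorem \ref{thm:lower}, Theorem \ref{thm:upper} and Proposition \ref{prop:rank}.
\end{remark*}

The hypothesis of Proposition \ref{prop:rank} passes to every Gorenstein quotient of $R$. This gives a statement about all derivatives of $F$.

\begin{corollary}
\label{cor:quotient}
Under the hypothesis of Proposition \ref{prop:rank}, let $w\in R^k$ be non-zero, with $k\leq r-2$. Then for a general linear form $l$, the map
\[
w\,l^{r-k-2}\colon R^1\rightarrow R^{r-1}
\]
has rank at least $(r-k)/(d-1)$.
\end{corollary}

\begin{proof}
The algebra $R'=R/(0:w)$ is Gorenstein of socle degree $r-k$, with socle functional $y\mapsto\int wy$. Its defining ideal contains $I$. For $v\in V$, we have $l^{r-k-2}v=0$ in $R'$ exactly when $w\,l^{r-k-2}v=0$ in $R$. Now apply Proposition \ref{prop:rank} to $R'$.
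\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to compute the socle degree and to remove the assumption on the field.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Equal degrees satisfy \eqref{eq:balanced}, so we assume only this condition. The algebra $R$ is Gorenstein, of socle degree
\[
r=n(d-1)-\sum_{i=1}^n(d-d_i)\geq(n-1)(d-1)+1 .
\]
If $\kk=\C$, the theorem follows from Proposition \ref{prop:rank}.

In general, the coefficients of $f_1,\ldots,f_n$ generate a subfield $\kk_0\subseteq\kk$ that is finitely generated over $\mathbb Q$, and hence embeds in $\C$. The property of being a regular sequence is unchanged by field extension. In bases defined over $\kk_0$, the determinant of $l^{r-2}\colon R^1\rightarrow R^{r-1}$ is a polynomial over $\kk_0$ in the coefficients of $l$. This polynomial is non-zero by the complex case. As $\kk$ is infinite, it is non-zero at a general linear form over $\kk$.
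\end{proof}

We record two consequences, over $\C$.

\begin{corollary}
\label{cor:jacobian}
Let $f\in S$ be a form of degree $e\geq3$ defining a smooth projective hypersurface, and let $R=S/(\partial f/\partial x_1,\ldots,\partial f/\partial x_n)$. For a general linear form $l$, the map $l^j\colon R^1\rightarrow R^{j+1}$ is injective for all $j\leq n(e-2)-2$.
\end{corollary}

\begin{proof}
The partial derivatives of $f$ form a regular sequence of forms of degree $e-1$, and $r=n(e-2)$. By Theorem \ref{thm:main}, the map $l^{r-2}$ is injective on $R^1$. Hence so is every lower power of $l$.
\end{proof}

\begin{corollary}
\label{cor:associated}
Let $F$ be the dual form of a complete intersection of $n$ forms of degree $d\geq2$, so that $F$ has degree $r=n(d-1)$.
\begin{enumerate}
\item The Hessian determinant of $F$ is non-zero. More generally, let $G\neq0$ be obtained by applying to $F$ a homogeneous constant coefficient differential operator of order $k\leq d-2$. Then the Hessian determinant of $G$ is non-zero.
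\item $\lct(F)=n/r$. This is the largest possible value for a form of degree $r$ in $n$ variables.
\item \textup{(Fedorchuk \cite{Fe})} $F$ is semistable for the action of $\mathrm{SL}(V)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The form $G$ is a multiple of $l\mapsto\int w\,l^{r-k}$ for some non-zero $w\in R^k$. This is the dual form of $R/(0:w)$. We have $r-k>(n-1)(d-1)\geq1$. By Corollary \ref{cor:quotient} and Lemma \ref{lem:hess}, its Hessian has generic rank at least $(r-k)/(d-1)>n-1$.

(2) Theorem \ref{thm:upper} gives $\lct\leq n/r$ for every form of degree $r$. Theorem \ref{thm:lower} gives $\lct(F)\geq1/(d-1)=n/r$.

(3) Suppose that $F$ is unstable. By the Hilbert--Mumford criterion, after a linear change of coordinates there are integer weights $w_i$ for the $a_i$ such that every monomial of $F$ has weight greater than $\frac rn\sum_iw_i$. Adding a constant to the weights, we may assume that $w_i\geq0$. Consider the arc $\gamma=\sum_i\tau^{w_i}a_ix_i$ over $\C(a)[\tau]_{(\tau)}$, framed by the derivations $\partial/\partial a_i$. It has $\ord J(\gamma)=\sum_iw_i$ and $\ord F(\gamma)>(d-1)\sum_iw_i$. This contradicts Proposition \ref{prop:key}.
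\end{proof}

\section{Concluding Remarks}

Some restriction on the characteristic is necessary in Theorem \ref{thm:main}. In characteristic two, every linear form in $\kk[x,y,z]/(x^2,y^2,z^2)$ has square zero, so the map $l\colon R^1\rightarrow R^2$ is never injective.

For a complete intersection that violates \eqref{eq:balanced}, our argument gives only the lower bound $r/(d-1)$ for the rank of $l^{r-2}$ on $R^1$. The threshold alone cannot do better in general. For example, the dual form $\prod_ia_i^{d_i-1}$ of a monomial complete intersection has threshold exactly $1/(d-1)$, although its Hessian is non-zero. Most coinvariant rings violate \eqref{eq:balanced}, so the theorem of \cite{McD} is not a special case of ours, even in degree one.

The strong Lefschetz property in degree $i\geq2$ is equivalent to the non-vanishing of the $i$-th higher Hessian of $F$ \cite{MW}. Theorem \ref{thm:lower} applies to $F$ and to all of its non-constant derivatives. What is missing is an analogue of Lemma \ref{lem:GN} that would produce a family of arcs from the kernel of a higher Hessian. It would be interesting to know whether one exists for complete intersections.

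\end{document}
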